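\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Con}[Thm]{Construction}
\newtheorem{Question}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Automorphism towers and the first beth fixed point]
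{The automorphism tower of a countable group can reach the first beth fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hamkins proved that the automorphism tower of every group terminates, by an argument which gives no explicit bound. We construct in $ZFC$ a countable group whose tower first becomes centreless at the least cardinal $\theta$ such that $\theta=\beth_\theta$. Hence Hamkins' theorem, even for countable groups, cannot be proved from Zermelo set theory, Choice, $\Sigma_1$-Replacement and the existence of every $V_\alpha$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Conjugation defines a homomorphism from any group $G$ to $\Aut G$, whose kernel is the centre of $G$. By iterating this map, we obtain the \emph{automorphism tower}
\[
G=G_0\to G_1\to\dots\to G_\alpha\to G_{\alpha+1}\to\dots,
\]
where $G_{\alpha+1}=\Aut G_\alpha$ and direct limits are taken at limit ordinals. Its \emph{height} $\tau(G)$ is the least $\alpha$ for which $G_\alpha\to G_{\alpha+1}$ is an isomorphism.

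For centreless groups there are explicit bounds. Wielandt \cite{w} showed that $\tau(G)$ is finite when $G$ is finite, and Thomas \cite{t1,t2} showed that $\tau(G)<(2^\kappa)^+$ when $G$ has infinite cardinality $\kappa$. Just, Shelah and Thomas \cite{jst} used forcing to show that, for uncountable $\kappa$, this bound admits no explicit improvement in $ZFC$. Shelah \cite{sh} obtained heights beyond $2^\kappa$ in $ZFC$ for certain singular $\kappa$. Recently Halevi and Kaplan \cite{hk} constructed, for every infinite $\kappa$, a centreless group of cardinality $\kappa$ and height $\kappa^+$. In particular, a countable group can have height $\omega_1$.

For arbitrary groups, the basic result is the following.

\begin{Thm}[Hamkins \cite{h1}]\label{T:hamkins}
The automorphism tower of every group terminates.
\end{Thm}

The proof uses Replacement to find a stage at which the tower is centreless. It gives no explicit estimate for this stage, and Hamkins \cite{h2} asked how tall the towers can really be. One might hope for a more informative group-theoretic proof, giving a bound such as $\beth_{|G|^+}$. Our main result excludes every bound that is built from $|G|$ by finitely many applications of cardinal arithmetic and the beth function. Throughout the paper, let
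\[
\lambda_0=\omega,\qquad \lambda_{n+1}=\beth_{\lambda_n},\qquad \theta=\sup_n\lambda_n .
\]
Thus $\theta$ is the least cardinal such that $\theta=\beth_\theta$.

\begin{Thm}\label{T:main}
There exists a countable group $G$ such that $G_\alpha$ has a nontrivial centre for every $\alpha<\theta$, while $G_\theta$ is centreless. In particular, $\tau(G)\geq\theta$.
\end{Thm}

\begin{Cor}\label{C:main}
The restriction of Theorem \ref{T:hamkins} to countable groups is not provable in Zermelo set theory with Choice, $\Sigma_1$-Replacement, and the axioms that every well-ordering is isomorphic to an ordinal and that $V_\alpha$ exists for every ordinal $\alpha$.
\end{Cor}

\begin{proof}
These axioms hold in $V_\theta=H(\theta)$; for $\Sigma_1$-Replacement, use L\'evy reflection. Since $|G_\alpha|\leq\beth_\alpha$, this model computes $G_\alpha$ correctly for each $\alpha<\theta$. So it believes that the tower of $G$ never terminates.
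\end{proof}

For comparison, Friedman \cite{f} showed that Borel determinacy requires $\omega_1$ iterations of the power set operation; but Borel determinacy holds in $V_\theta$. We have not determined the supremum of the heights of countable groups.

\begin{Question}
Does there exist a countable group $G$ such that $G_\theta$ has a nontrivial centre?
\end{Question}

As in \cite{t1,jst}, we will make an automorphism tower imitate a normaliser tower. The new feature is that the ambient group of the normaliser tower can grow. If a group with a central involution has an elementary abelian $2$-quotient $E$, then its central automorphisms produce a copy of $E$ on which $GL(E)$ is free to act. The proof has three parts.
\begin{enumerate}
\item In Sections \ref{S:anchors} and \ref{S:schedule}, we reduce Theorem \ref{T:main} to the existence of a growing normaliser tower, called a \emph{schedule}. The centre is supplied by a sequence of hypercentral modules. The $n^{th}$ of these lasts long enough for the tower to reach cardinality $\lambda_{n+1}$ and create the next one.
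\item In Sections \ref{S:machines} and \ref{S:reproduce}, we construct \emph{machines}. The normaliser tower of each machine produces an abelian quotient which encodes the next machine, and every third machine is a power set larger. At a limit ordinal, the next machine is assembled from pieces left by its predecessors.
\item In Section \ref{S:tower}, we check that these machines yield a schedule.
\end{enumerate}

The use of hypercentral modules to control the length of a tower comes from Hartley \cite{ha} and Halevi and Kaplan \cite{hk}. Our use of inverse limits to obtain free objects of cardinality $2^\kappa$ is related to L\"ucke and Shelah \cite{ls}. The realisation of algebras by representations of quivers, and the diagonal argument in Section \ref{S:reproduce}, are standard devices.

We write $\F$ for the field with two elements and $k$ for its algebraic closure. Unless we say otherwise, spaces, $\Hom$, $\otimes$ and $GL$ are over $\F$. The subgroup of $H$ generated by the squares is $H^2$, and $H$ is \emph{$2$-perfect} if $H=H^2$. A group is \emph{hypoabelian} if it has no nontrivial perfect subgroups. An element of an inverse limit is called a \emph{thread}.

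\section{Some perfect groups and their automorphisms}\label{S:anchors}

In this section, we will describe the normal subgroups which appear in our tower. Let $V$ be an infinite-dimensional space.

\begin{Lem}\label{L:gl}
Let $D$, $Z$ be spaces, and let $N^+=\Hom(D,V)$ and $N^-=\Hom(V,Z)$.
\begin{enumerate}
\item[(a)] Each element of $GL(V)$ is a product of four commutators.
\item[(b)] $GL(V)$ is directly indecomposable and has no nontrivial soluble normal subgroups.
\item[(c)] Some element of $\F[GL(V)]$ acts as $1$ on $N^+$ and as $0$ on $N^-$.
\item[(d)] $H^1(GL(V),N^\pm)=0$.
\item[(e)] $H^1(GL(V),\End V/\F)=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) By \cite{sp}, each element is a product of four elements $1+n$ with $n^2=0$. Choose $c$ which satisfies $c^2+c+1=0$ on $\ker n$ and fixes a complement pointwise. Then $c-1$ acts bijectively on $\Hom(V/\ker n,\ker n)$, so $1+n$ is a commutator.

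(b) The transvections generate a nonabelian simple normal subgroup with trivial centraliser.

(c) Choose $u\in GL(V)$ with $u^3+u+1=0$. Its minimal polynomials on $N^+$ and $N^-$ divide the coprime polynomials $x^3+x+1$ and $x^3+x^2+1$ respectively.

(d) If a cocycle $d$ vanishes on a subgroup which has no nonzero fixed vectors, then it vanishes on the normaliser of that subgroup. Choose $c$ with $c^2+c+1=0$. We can suppose that $d(c)=0$. Let $g:x\mapsto x+\phi(x)v$ be a transvection such that $\phi(cv)=1$. Then $V=\langle v,cv\rangle\oplus(\ker\phi\cap\ker\phi c)$, and correspondingly $c=c_1c_2$. Now $d$ vanishes on $\langle c_1,c_2\rangle$, which is normalised by $g$. So $d(g)=0$. Every other transvection is a product of two such elements. Hence $d$ vanishes on the normal subgroup generated by the transvections, and so $d=0$.

(e) By \cite{hm}, $GL(V)$ is acyclic, so $H^2(GL(V),\F)=0$. Thus it suffices to show that every module extension $\widetilde V$ of $V$ by $V$ splits. Write $V=\F v\oplus V'$. By (a) and (d), $v$ has a lift $\widetilde v$ fixed by $GL(V')$. The stabiliser of $v$ is $V'^*\rtimes GL(V')$. The cocycle $u\mapsto u\widetilde v-\widetilde v$ on $V'^*$ is $GL(V')$-equivariant. By (c), it vanishes modulo $\F v$. It is then an invariant functional on $V'^*$, and so is zero. Hence $gv\mapsto g\widetilde v$ defines an equivariant section. This section is additive: any two independent vectors have the form $x,cx$, where $c^2+c+1$ vanishes on $V$ and therefore on $\widetilde V$.
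\end{proof}

Let $\Theta=A\Gamma L(1,8)$. This group is soluble and $2$-perfect. Let $J_3$ be the $\Theta$-module of all functions $\F_8\to\F$, and let $J_1$ be the submodule of affine functions. Then $J_3$ is projective. Its filtration by degree is its socle series under the translations. The factors are $\F$, two nonisomorphic absolutely irreducible modules of dimension $3$, and $\F$. So $J_3$ is uniserial. Also $J_1/\F$ is not isomorphic to the module of translations. It follows that
\begin{itemize}
\item $H^1(\Theta,J_3)=H^1(\Theta,J_1)=H^1(\Theta,J_1/\F)=0$;
\item $\End_\Theta J_3=\F[\epsilon]$, where $\epsilon^2=0$ and $\epsilon J_3=\F$;
\item $J_3/\F$, $J_1$ and $J_1/\F$ have no nontrivial automorphisms; and
\item $J_1$ has no nonzero trivial quotient.
\end{itemize}

\begin{Def}
Suppose that $0<\dim D,\dim Z\leq\dim V$. Let $S(D,V,Z)$ be the group of block upper triangular matrices on $Z\oplus V\oplus D$ with diagonal $(1,g,1)$, where $g\in GL(V)$. Its centre is $\Hom(D,Z)$, and its central quotient is
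\[
\ol S(D,V,Z)=(N^+\oplus N^-)\rtimes GL(V).
\]
If $D=E\oplus D'$ and $E$, $D'$, $Z$ are infinite-dimensional, let
\[
S^+(E,D',V,Z)=\bigl(S(D,V,Z)/\Hom(D',Z)\bigr)\rtimes\bigl(GL(D')\times GL(Z)\bigr).
\]
Finally let $S^\circ(V)=\bigl((J_3/\F)\otimes V\oplus\End V\bigr)\rtimes GL(V)$, and let $\ol S{}^\circ(V)$ be its quotient by its centre $\F$.
\end{Def}

\begin{Lem}\label{L:anchors}
The groups $S$, $S^+$, $S^\circ$ are perfect, and their commutator widths have a common finite bound. The groups $\ol S$, $S^+$, $\ol S{}^\circ$ are centreless and directly indecomposable, and no two of different kinds are isomorphic. Furthermore, up to inner automorphisms:
\begin{enumerate}
\item[(a)] every isomorphism between groups of the form $\ol S$ is induced by isomorphisms of the three spaces, and those of $D$ and $Z$ are unique;
\item[(b)] every isomorphism between groups of the form $S^+$ is induced by isomorphisms of the four spaces, and that of $E$ is unique;
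\item[(c)] every automorphism of $\ol S{}^\circ(V)$ is induced by a unique element of $GL(J_3/\F)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $R=\End V$, and let $e$ be an idempotent whose image and kernel have dimension $\dim V$. Then $R\cong M_2(R)$, so $R$ is spanned by its units. The matrix $\operatorname{diag}(r,r)$ is a sum of three conjugates of elements of $eR(1-e)$. Both $\operatorname{diag}(r,r,r,\dots)$ and $\operatorname{diag}(0,r,r,\dots)$ are conjugate to matrices of the form $\operatorname{diag}(r',r')$. So every element of $R$ is a sum of boundedly many conjugates of elements of $eR(1-e)$. Each of these is a commutator with an element of $GL(V)$, and is a difference of two conjugates of $e$. Similarly each element of $N^\pm$ is a commutator with an element of order $3$, and each element of $\Hom(D,Z)$ is a commutator of elements of $N^+$ and $N^-$. Together with Lemma \ref{L:gl}(a), this proves the first assertion.

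In each of $\ol S$, $S^+$, $\ol S{}^\circ$, the soluble radical $N$ contains its centraliser and satisfies $N=[N,GL(V)]$. In a direct decomposition, one factor covers $GL(V)$ modulo $N$. That factor contains $N$, and so the other is trivial. The radical is nonabelian only in $S^+$. In $\ol S$, but not in $\ol S{}^\circ$, some element of order $3$ acts on the radical without nontrivial fixed points.

(a) The minimal submodules of $N^+$ are copies of $V$, and those of $N^-$ are copies of the strictly larger space $V^*$. So an isomorphism sends a copy of $V$ to a copy of $V$, and we can suppose that it is an automorphism inducing the identity on $GL(V)$. By Lemma \ref{L:gl}(c), it preserves $N^+$ and $N^-$. These are isomorphic to one-sided ideals of $R$ generated by idempotents, so their automorphism groups are $GL(D)$ and $GL(Z)$. Now apply Lemma \ref{L:gl}(d).

(b) Of the three factors of $S^+/N$, only $GL(V)$ acts on $N/[N,N]$ with no nonzero trivial quotient. So isomorphisms preserve its preimage $S/\Hom(D',Z)$. The map on $D$ given by (a) must respect the action of $GL(D')$, and hence the decomposition of $D$. Thus we can suppose that we have an automorphism which is trivial on this perfect subgroup. It is then given by a cocycle of $GL(D')\times GL(Z)$ in $\Hom(E,Z)$, and is inner by Lemma \ref{L:gl}(d).

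(c) A nonscalar endomorphism has at least $|V^*|$ conjugates under transvections. So, as in (a), we can suppose that the automorphism induces the identity on $GL(V)$ and preserves $(J_3/\F)\otimes V$. The module $R/\F$ is generated by $e$, which is the only nonzero element of $N$ fixed by $GL(eV)\times GL((1-e)V)$. So $R/\F$ is fixed pointwise. Now apply Lemma \ref{L:gl}(d) and (e).
\end{proof}

For each $n$, let $Q_n$ be the free group on $\{x_i,y_i\mid i<\lambda_n\}$, and let $L_n=Q_n*\Q$. Let $\sigma_n$ be the automorphism of order $3$ which fixes $\Q$ and sends $x_i\mapsto y_i\mapsto(x_iy_i)^{-1}$. Then $L_n\rtimes\langle\sigma_n\rangle$ is $2$-perfect, and it acts on the permutation module $O_n=\F[L_n/\Q]$. We call the dual module $T=O_n^*$ the $n^{th}$ \emph{timer}. Let $(T_\alpha)$ be its upper central series under $L_n$; thus $T_0=0$, $T_{\alpha+1}/T_\alpha=(T/T_\alpha)^{L_n}$, and unions are taken at limits.

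\begin{Lem}\label{L:timer}
\begin{enumerate}
\item[(a)] The $L_n$-module $O_n$ has no nontrivial automorphisms.
\item[(b)] $H^1(L_n,T/T_\alpha)=0$. Hence $T_{\alpha+2}/T_{\alpha+1}=\Hom(L_n/L_n^2,T_{\alpha+1}/T_\alpha)$.
\item[(c)] $T_\alpha\neq T_{\alpha+1}$ for all $\alpha<\lambda_n^+$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) holds because $\Q$ has only one finite orbit on $L_n/\Q$. By Shapiro's Lemma, $H^1(L_n,T)=H^1(\Q,\F)=0$. Since $\Q$ is $2$-perfect, it acts trivially on $T_\alpha$, and so $H^2(L_n,T_\alpha)=H^2(\Q,T_\alpha)=0$. This proves (b).

For (c), consider the space with basis $\{v_\beta\mid\beta\leq\alpha\}$. Let $\Q$ act trivially, and let the generators of $Q_n$ run through the transvections $v_\beta\mapsto v_\beta+v_\gamma$, where $\gamma<\beta$. This module has hypercentral length $\alpha+1$, and every nonzero submodule contains $v_0$. The coefficient of $v_0$ therefore induces an embedding into the coinduced module $T$.
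\end{proof}

\section{Converting schedules into automorphism towers}\label{S:schedule}

In this section, we will reduce Theorem \ref{T:main} to a statement about normalisers.

\begin{Def}\label{D:schedule}
A \emph{schedule} consists of the following data.
\begin{itemize}
\item \emph{Switching times} $s_n$, for $n<\omega$, which are cofinal in $\theta$. We require that $s_0<\omega$, that $s_n+\omega<s_{n+1}<\lambda_n^+$, and that $s_{n+1}$ has the form $\beta+2$.
\item Increasing \emph{birth times} $b_j\in(s_0,\theta)$ of the form $\beta+2$, and spaces $E_j$, for $0<j<\theta$. The intervals $[b_j-2,b_j+2]$ and $[s_n,s_n+4]$ are pairwise disjoint, and $\dim E_j\geq\lambda_n$ whenever $b_j>s_n$.
\item A nontrivial countable group $W_0$, and a continuous ascending chain of hypoabelian groups
\[
H_t\leqslant W_0\times\prod_{b_j\leq t}GL(E_j),\qquad s_0+2\leq t<\theta.
\]
\end{itemize}
These must satisfy three conditions.
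\begin{enumerate}
\item[(S1)] Let $\mathbb W_t$ be the direct product of $W_0$ with the group of those automorphisms of $\bigoplus_{b_j\leq t}E_j$ which permute the summands. Then $H_{t+1}$ projects isomorphically onto the normaliser of $H_t$ in $\mathbb W_t$.
\item[(S2)] There is an epimorphism $H_t\to E(t)\times\Lambda(t)$ with $2$-perfect kernel. Conjugation by $H_{t+1}$ preserves the kernel and both factors, and the maps $H_t\to\Lambda(t)$ extend one another. The space $E(t)$, and the action of $H_{t+1}$ on it, are given by the table below; at all other times, $E(t)=0$. The group $\Lambda(t)$ is the direct product of the groups introduced in the last column up to time $t$, except that $\sigma_{n-1}$ enlarges the factor $L_{n-1}$ to $L_{n-1}\rtimes\langle\sigma_{n-1}\rangle$. Here $\Theta_n$, $\Theta_n'$ are copies of $\Theta$, and the rows $s_0$, $s_0+1$ are omitted.
\[
\begin{array}{c|c|l|c}
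t&E(t)&\text{action of }H_{t+1}&\text{new in }\Lambda(t)\\ \hline
b_j-2&E_j&\text{trivial}&\\
b_j-1&E_j&\text{the given action on }E_j&\\ \hline
s_n&J_3^*&\text{via }\Theta_n&\sigma_{n-1}\\
s_n+1&0&&\Theta_n\\
s_n+2&J_1^*\oplus O_n&\text{via }\Theta_n'\text{ on }J_1^*,\text{ trivial on }O_n&\\
s_n+3&O_n&\text{via }L_n&\Theta_n'\\
s_n+4&0&&L_n
\end{array}
\]
\item[(S3)] For $H=H_{b_j}$, we have $E_j^H=0$ and $H_0(H,E_j)=H_1(H,E_j)=0$.
\end{enumerate}
\end{Def}

\begin{Thm}\label{T:reduction}
If there exists a schedule, then Theorem \ref{T:main} holds.
\end{Thm}

\begin{proof}
By Minasyan \cite{m}, every countable group is the outer automorphism group of a finitely generated group with exactly two conjugacy classes. So there is a countable nonabelian simple group $N_0$ with $\Out N_0=W_0$. Let $\widetilde H_t$ be the fibre product of $H_t$ and $\Aut N_0$ over $W_0$. Let $2.Sp_6(2)$ be the perfect double cover of the complete simple group $Sp_6(2)$, and let
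\[
G=2.Sp_6(2)\times\widetilde H_{s_0+2}.
\]
Then $G$ is countable. We index its tower starting from $s_0+2$, which does not affect the infinite stages.

We will prove by induction that $G_t=(S_t\times A_t)\rtimes\widetilde H_t$, with the natural maps between these groups. Here $A_t$ is an $\F H_t$-module, and $S_t$ is a product of \emph{anchors}. The anchors are central quotients of the following groups.
\begin{itemize}
\item $2.Sp_6(2)$.
\item $S^\circ(Y_n)$ for $n\geq1$ and $t\geq s_n+2$, on which $H_t$ acts via $\Theta_n$.
\item $S(O_n,O_n^*,\F)$ for $t\geq s_n+4$, on which $H_t$ acts via its action on the first argument $O_n$. The centre of this group is the $n^{th}$ timer.
\item The \emph{ordinary} anchors: $S(E_j\oplus D_j,V_j,Z_j)$ for $t=b_j,b_j+1$, and $S^+(E_j,D_j,V_j,Z_j)$ for $t\geq b_j+2$. Here $H_t$ acts via its action on $E_j$.
\end{itemize}
At successor stages, $S_t$ is the full direct product, apart from one central amalgamation when $t=b_j$. At limit stages, it consists of the elements of bounded support.

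Call an $H_t$-module \emph{inert} if its $H^0$ and $H^1$ vanish. This property persists at all later stages. As part of the induction, we show that $C_t=Z(S_t)\times A_t$ is the direct sum of finitely many inert modules and the following \emph{active} part.
\[
\begin{array}{c|l}
t&\text{active part}\\ \hline
s_n+1&J_3\otimes Y_n\leqslant A_t\\
s_n+2&\F\leqslant Z(S_t)\\
s_n+3&J_1\oplus O_n^*\leqslant A_t,\text{ with trivial action on }O_n^*\\
s_n+4+\alpha\leq s_{n+1}&T/T_\alpha\leqslant Z(S_t),\text{ where }T\text{ is the }n^{th}\text{ timer}
\end{array}
\]
When $t=b_j-1$, the active part also includes the trivial module $V_j\leqslant A_t$. The inert summands of $A_t$ are the modules $J_1/\F$ for the groups $\Theta_n'$ with $s_n+4\leq t$.

\begin{Claim}\label{C:step}
$\Aut G_t$ is generated by
\begin{enumerate}
\item[(i)] the actions of $\widetilde H_{t+1}$ and of the full product of the anchors;
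\item[(ii)] the cocycles in $Z^1(H_t,C_t)$;
\item[(iii)] the module automorphisms of $C_t$ which fix $Z(S_t)$ pointwise; and
\item[(iv)] when $t=b_j+1$, the action of $GL(D_j)\times GL(Z_j)$ on the newest anchor.
\end{enumerate}
\end{Claim}

\begin{proof}[Proof of Claim \ref{C:step}]
These are all automorphisms. For (i) at a limit stage, note that each element of $H_t$ centralises all sufficiently late anchors.

Let $\varphi\in\Aut G_t$. By Lemma \ref{L:anchors}, $S_t\times N_0$ is the largest perfect subgroup of $G_t$. Its centraliser is $C_t$, because $H_t$ embeds in $\mathbb W_t$. So $\varphi$ induces an automorphism of $H_t$. In any direct decomposition of $(S_t\times N_0)/Z(S_t)$, the image of each anchor lies in one factor, since it is perfect, normal and indecomposable. Hence these images and $N_0$ are precisely the indecomposable direct factors, and $\varphi$ permutes them.

By Lemma \ref{L:anchors}, $\varphi$ preserves $N_0$ and the set of ordinary anchors. By (S3), the decomposition $E_j\oplus D_j$ is determined by the action of $H_t$. Thus $\varphi$ induces an element of $\mathbb W_t$ which normalises $H_t$. Using (S1) and (i), we can suppose that this element is trivial. Then $\varphi$ centralises $H_t$.

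The remaining anchors are distinguished by the kernels of the outer actions of $H_t$. So each is preserved, and $\varphi$ induces an automorphism of the corresponding module $O_n$ or $J_3/\F$. This automorphism is trivial. Using (i) again, we can suppose that $\varphi$ is trivial on $N_0$ and on every anchor, except possibly for an element of $GL(D_j)\times GL(Z_j)$ when $t=b_j$ or $b_j+1$. If $t=b_j$, then $\Hom(D_j,Z_j)$ is amalgamated with a subgroup of the timer, as described below, and so this element is trivial. If $t=b_j+1$, remove it by (iv).

Now $\varphi$ is trivial modulo $C_t$, which is the centraliser of $N_0$ and the anchors. Hence it is trivial on the perfect group $S_t$, and is a product of automorphisms of types (ii) and (iii).
\end{proof}

The inert summands contribute only inner automorphisms to (ii). They contribute nothing to (iii): they have no nonzero fixed vectors, and each of $\Theta_n$, $\Theta_n'$ acts nontrivially on at most one summand of $C_t$.

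Suppose that $H_t$ acts on a module $C$ through a factor $\Lambda'$ of $\Lambda(t)$, that $H^1(\Lambda',C)=0$, and that the other factors are $2$-perfect. Then (S2) gives
\begin{equation}\label{E:cocycle}
Z^1(H_t,C)=C/C^{H_t}\oplus\Hom(E(t),C^{H_t}).
\end{equation}
In particular, while a timer is active and $E(t)=0$, it simply loses its lowest layer. Limit stages present no difficulty. It remains to consider births and switches.

\emph{Births.} Let the active part at time $b_j-2$ be $T/T_\alpha$. By \eqref{E:cocycle}, the next stage has the new trivial summand $V_j=\Hom(E_j,T_{\alpha+1}/T_\alpha)$. Let $D_j=L_n/L_n^2$ and $Z_j=T_{\alpha+2}/T_{\alpha+1}$. By Lemma \ref{L:timer}, these spaces are infinite-dimensional, and $E_j$, $D_j$, $Z_j$ have dimension at most $\dim V_j$.

At time $b_j-1$, (ii) supplies $\Hom(E_j\oplus D_j,V_j\oplus Z_j)$ and (iii) supplies $\Hom(V_j,Z_j)\rtimes GL(V_j)$. Together these form $S(E_j\oplus D_j,V_j,Z_j)$. Its subgroup $\Hom(D_j,Z_j)$ consists of inner automorphisms, and is identified with $T_{\alpha+3}/T_{\alpha+2}$. This subgroup dies at the next step. The rest of the centre of the new anchor is $\Hom(E_j,Z_j)$, which is inert by (S3). One step later, (iv) turns the anchor into $S^+$.

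\emph{Switches.} Let $n\geq1$. At time $s_n$, the centre is the space $Y_n$ of fixed points of $\sigma_{n-1}$ in the lowest remaining layer of the old timer. This layer has the form $\Hom(D\otimes D,Z)$, where $D=L_{n-1}/L_{n-1}^2$ and $Z\neq0$. Since $D\otimes D$ contains infinitely many copies of the regular $\langle\sigma_{n-1}\rangle$-module, $Y_n$ is infinite-dimensional.

By \eqref{E:cocycle}, the module $J_3\otimes Y_n$ appears at time $s_n+1$. What is left of the old timer is inert, because $H^1$ and $H^2$ of $L_{n-1}\rtimes\langle\sigma_{n-1}\rangle$ with coefficients in $Y_n$ vanish. Next, (ii) supplies $(J_3/\F)\otimes Y_n$ and (iii) supplies $(1+\epsilon\End Y_n)\rtimes GL(Y_n)$. So $S^\circ(Y_n)$ appears at time $s_n+2$, with centre $\F$.

Now let $n\geq0$. By \eqref{E:cocycle}, the active part at time $s_n+3$ is $J_1\oplus O_n^*$. As in the case of a birth, (ii) and (iii) then supply $S(O_n,O_n^*,\F)$. This time there is no amalgamation, and $J_1$ is replaced by the inert module $J_1/\F$.

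This completes the induction. The centre of $G_t$ is $C_t^{H_t}$. By Lemma \ref{L:timer}(c), it is nontrivial for every $t<\theta$. Only inert summands survive to stage $\theta$, and so $G_\theta$ is centreless.
\end{proof}

\section{Machines}\label{S:machines}

In this section, we will show how to prescribe the normaliser tower which starts inside a new factor $GL(E_j)$.

\begin{Def}
A \emph{line} consists of a set $\Omega$, an ordinal $\rho>0$, called its length, and a function $f:\Omega\to\rho+1$. Let $A$ be the rational vector space with basis $\Omega\times\rho$, and let $A(f)$ be spanned by the pairs $(p,\beta)$ with $\beta<f(p)$. Let $U$ be the group of finitary upper unitriangular rational $\rho\times\rho$ matrices, acting on the second coordinate. In a \emph{delay line}, $f$ takes the value $\rho$ at one point, the \emph{base point}, and vanishes elsewhere.
\end{Def}

The group $U$ is divisible, torsion-free and locally nilpotent. It is also hypoabelian, since it acts faithfully and hypercentrally on $A$. Writing $f+\beta$ for $\min(f+\beta,\rho)$, we have
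\begin{equation}\label{E:line}
\{a\in A\mid[a,U]\subseteq A(f+\beta)\}=A(f+\beta+1).
\end{equation}

\begin{Def}
A \emph{machine} $M$ is an inverse system of groups $Y_i$ over a directed set, together with, for each $i$, a family of lines on whose sets $\Omega$ the group $Y_i$ acts. The action need not preserve $f$. The machine is \emph{discrete} if it has only one index.
\end{Def}

Taking direct sums over the lines at $i$, define
\[
I_i=\bigoplus(A(f)\rtimes U),\qquad
\ol W_i=\Bigl(\bigoplus(A\rtimes U)\Bigr)\rtimes Y_i,\qquad
W_i=\Q[\ol W_i/I_i]\rtimes\ol W_i .
\]
Let $\Delta_i\cong\Q$ be the span of the trivial coset. Then $C_{W_i}(\Delta_i)=\Q[\ol W_i/I_i]\rtimes I_i$. This group is left-orderable, so its group algebra over $k$ has only the trivial units; see \cite[Chapter 13]{p}.

Let $R(M)$ be the algebra of those elements of $\prod_ik[W_i]$ whose images in the algebras $k[Y_i]$ form a thread. Let
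\[
W(M)=k^*\times\Bigl(R(M)\cap\prod_iW_i\Bigr).
\]

\begin{Def}
A \emph{realisation} of $M$ consists of
\begin{itemize}
\item a partition of the indices of $M$ into \emph{levels} $\eta$;
\item a $k$-space $E=\bigoplus_\eta(E_\eta^+\oplus E_\eta^-)$ with nonzero summands;
\item a family of \emph{arrows}, each a $k$-linear map from some $E_\eta^+$ to some $E_{\eta'}^-$, extended by zero, whose images span $E^-=\bigoplus_\eta E_\eta^-$; and
\item an isomorphism from $R(M)$ onto the algebra of $k$-endomorphisms which preserve every summand and commute with every arrow.
\end{itemize}
Let $\Gamma_0=\bigl(\bigoplus_{\text{arrows}}k\bigr)\rtimes\bigoplus_\eta(k^*\times k^*)$. It acts on $E$: the copy of $k$ for the arrow $a$ acts by the maps $1+xa$, and each \emph{torus} $k^*$ acts by scalars on one summand. Let $\Delta=\bigoplus_\eta\Q\leqslant W(M)$, where the $\eta^{th}$ copy of $\Q$ is embedded diagonally in the $\Delta_i$ of level $\eta$. Finally let $\Gamma=\Gamma_0\times\Delta$.
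\end{Def}

The \emph{standard realisation} is defined as follows. Take a source $k[W_i]$ for each $i$. For each $w\in W_i$, take a new sink $k[W_i]$, with two arrows from this source: the identity and right multiplication by $w$. For each $i'<i$, take a new sink $k[Y_{i'}]$, with the natural arrows from $k[W_{i'}]$ and $k[W_i]$. Let $E_\eta^+$ and $E_\eta^-$ be the sums of these sources and sinks for $i$ of level $\eta$. The first kind of sink forces an endomorphism to act on each source by left multiplication, and the second kind gives the compatibility in the definition of $R(M)$. Unless we say otherwise, there is just one level.

\begin{Lem}\label{L:homology}
For every realisation, $E^\Gamma$, $H_0(\Gamma,E)$, $H_1(\Gamma,E)$ and $H_0(\Gamma,E\otimes E)$ are all zero.
\end{Lem}

\begin{proof}
Clearly $E^\Gamma=0$. Since homology commutes with direct limits, we can suppose that there are finitely many levels. Then $\Gamma$ contains a central scalar $x$ of order $7$. As an $\F$-linear map on $E$, it has eigenvalues $x,x^2,x^4$. None of these, and no product of two of them, is $1$.
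\end{proof}

\begin{Lem}\label{L:confine}
Let $E$ be a realisation of $M$, and let $g\in GL(E)$. Suppose that $g^{-1}\Delta g\leqslant W(M)$, and that $g\gamma g^{-1}\in W(M)\gamma$ for all $\gamma\in\Gamma_0$. Then $g\in W(M)$.
\end{Lem}

\begin{proof}
Write $g\gamma g^{-1}=c(\gamma)\gamma$. Since $W(M)$ centralises $\Gamma_0$, the map $c$ is a homomorphism, and its values centralise $\Delta$. As $\Gamma_0$ is a torsion group, these values lie in $k^*$. Hence $g$ commutes with the arrows, and so preserves $E^-$. Each torus acts trivially on either $E^-$ or $E/E^-$. Thus $c=1$, and $g=(g_i)$ is a unit of $R(M)$.

Conjugation by $g_i$ gives a homomorphism $\psi:\Delta_i\to W_i$, up to scalars. The divisible group $\Delta_i$ acts on the finite support of $g_i$ by $x\mapsto\delta x\psi(\delta)^{-1}$, and so acts trivially. Hence this support lies in a single coset of $C_{W_i}(\Delta_i)$, and $g_i$ is a trivial unit. By compatibility, the scalar coefficients of the $g_i$ agree.
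\end{proof}

We will use three kinds of machine to \emph{expose} a realisation $E$. Each has distinguished subgroups
\[
Y^1\leqslant Y^2=Y^1\rtimes\Gamma\leqslant\varprojlim Y_i
\]
and a $\Gamma$-equivariant epimorphism $Y^1\to E$ with $2$-perfect kernel. The lines are designed so that $Y^1$ enters the normaliser tower at a prescribed time, and $Y^2$ enters two steps later. A delay line on a coset space always has the trivial coset as its base point.

\begin{Con}\label{Con:C}
Given a machine $M$, let $E$ be its standard realisation. Let $C(M)$ be the discrete machine with group $Y^2=E\rtimes\Gamma$, with $Y^1=E$, and with delay lines of lengths $8$ and $10$ on $Y^2$ and $Y^2/Y^1$.
\end{Con}

\begin{Con}\label{Con:B}
Suppose that a discrete machine $M$ is the union of a well-ordered chain of submachines $M(\xi)$. (An \emph{embedding} of machines consists of injections on the indices, groups and sets $\Omega$ which preserve all the structure.) Let $Y^2=E\rtimes\Gamma$ and $Y^1=E$ come from the standard realisation of $M$, and define $Y_\xi=E(\xi)\rtimes\Gamma(\xi)$ similarly from $M(\xi)$.

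Then $Y_\xi$ is a retract of $Y^2$: kill the arrows and basis vectors which do not come from $M(\xi)$. This is a homomorphism, since the complement of a subgroup is invariant under multiplication by that subgroup on either side. These retractions make the $Y_\xi$ into an inverse system. Let $Y_{<\xi}$ be the subgroup generated by the earlier terms. At the index $\xi$, place delay lines of lengths $\omega$ and $\omega+2$ on $Y_\xi/Y_{<\xi}$ and $Y_\xi/E(\xi)Y_{<\xi}$.

Each element of $Y^2$ involves only finitely many arrows and basis vectors. It follows by induction on $\xi$ that a thread lies in $Y^2$ if and only if it moves only finitely many base points. Notice also that the part of this machine with indices at most $\xi$ depends only on the chain up to $M(\xi)$.
\end{Con}

The third construction is the one which increases cardinalities. Fix a finite relational language. A \emph{blueprint} is a functor from structures and embeddings to machines and embeddings which preserves directed unions, sends finite structures to countable machines, and uses only lines of length at most $\omega+2$. It is determined by its values on finite structures, and so can be coded by a subset of $\omega$.

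For a machine $M$, let $|M|$ be the disjoint union of all the $W_i$ and $Y_i$. The group $\Q$ acts on $|M|$, by left multiplication by $\Delta_i$ on $W_i$ and trivially on $Y_i$. Define a partial operation on $|M|$ as follows. If $x,y\in W_i$, then $x*y=xy$. If $x\in W_i$, $y\in Y_{i'}$ and $i'\leq i$, then $x*y$ is the image of $x$ in $Y_{i'}$.

A \emph{name} over a structure $\fA$ is a triple $(n,\bar a,\bar u)$, where $n<\omega$, $\bar a$ is a finite tuple of elements of $\fA$, and $\bar u$ is a finite tuple of subsets of $\fA$. Let $\cN$ be the set of names. For finite $F\subseteq\fA$, let $\cN_F$ be obtained by intersecting the sets $\bar u$ with $F$. Then $\cN=\varprojlim\cN_F$.

\begin{Def}
A family of machines $M(\fA)$, indexed by some class of structures, is \emph{definable} if there are partial surjections $\pi:\cN\to|M(\fA)|$ with the following property. Once the integers and the lengths of the tuples in the names have been fixed, each of the conditions
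\begin{gather*}
\pi\nu\text{ is defined},\qquad \pi\nu*\pi\nu'\text{ is defined},\\
\pi\nu*\pi\nu'=\pi\nu'',\qquad q\cdot\pi\nu=\pi\nu'\quad(q\in\Q)
\end{gather*}
is expressed by a first-order formula, independent of $\fA$, in which the sets occur as unary predicates.
\end{Def}

\begin{Con}\label{Con:P}
Given a definable family, we construct a blueprint $\Pi$ such that $\Pi(\fA)$ exposes a realisation of $M=M(\fA)$.

Let $E^-=k[\,|M|\,]$ and $E^+=E^-\otimes_kk[\cN]$. One arrow sends $x\otimes\nu$ to $x*\pi\nu$, or to $0$ if this is undefined. For each $F$ and each $\mu\in\cN_F$, another arrow sends $x\otimes\nu$ to $x$ if $\nu$ restricts to $\mu$, and to $0$ otherwise. The latter arrows force an endomorphism which acts as $g$ on $E^-$ to act as $g\otimes1$ on $E^+$. The first arrow then says that $g$ commutes with all the maps $x\mapsto x*y$; that is, $g\in R(M)$. So $E$ is a realisation with one level. Its group $\Gamma$ depends only on the universe of $\fA$.

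Write $\Gamma=k^*\times\Gamma'$, where $k^*$ acts by scalars, and let $\cO=k[\Gamma']$. The $\cO$-module $E$ has a presentation with generating set $\mathcal G=\cN\sqcup\cN^2$. The relators say which generators are zero, which are equal, and how $\Q$, the tori and the elements $1+xa$ act on the generators. Each relator involves at most two generators. The relators fall into countably many kinds, and those of one kind are parametrised by the tuples of elements and subsets of $\fA$ which satisfy a fixed first-order formula.

Let $\mathcal R$ be the set of these tuples, each labelled by its kind and equipped with Skolem functions for its formula. Let $\mathcal R_F$ be the set of \emph{approximations}: the subsets are given only on $F$, the Skolem functions are given only on tuples from $F$, and every instance of the Skolemised formula which can be evaluated is true. Then $\mathcal R=\varprojlim\mathcal R_F$. The relators define compatible maps $\phi:\cO[\mathcal R_F]\to\cO[\mathcal G_F]$ of free modules.

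The group $B$ of matrices $\left(\begin{smallmatrix}1&x\\0&y\end{smallmatrix}\right)$ over $k$, with $y\neq0$, acts on $\Omega_F=\cO[\mathcal G_F]\oplus\cO[\mathcal R_F]$ by $(e,r)\mapsto(e+x\phi(r),yr)$. Let $\Pi(\fA)$ consist of the groups
\[
Y_F=\Omega_F\rtimes(B\times\Gamma).
\]
At the index $\emptyset$, place delay lines of lengths $\omega$ and $\omega+2$ on the quotients $B\times\Gamma$ and $\Gamma$. At every index $F$, place a \emph{weight line} of length $\omega$ on $\Omega_F$, with the affine action. Its function is $f(p)=\lfloor\log_2(1+\|p\|)\rfloor$, where $\|p\|$ is the number of nonzero coordinates of $p$. Let
\[
Y^1=(\cO[\mathcal G]\oplus\cO[\mathcal R])\rtimes B,\qquad Y^2=Y^1\rtimes\Gamma .
\]
The normal closure of $B$ in $Y^1$ is $2$-perfect, and the quotient by it is $E$.

A thread $(p_F)$ with $\|p_F\|$ bounded belongs to $\cO[\mathcal G]\oplus\cO[\mathcal R]$, since its supports eventually map bijectively onto one another. Also $B\times\Gamma$ multiplies $\|p\|$ by at most $3$. Hence a thread of $(Y_F)$ lies in $Y^2$ if and only if it changes the functions $f$ of the weight lines by a uniformly bounded amount.

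The definition of $\Pi(\fA)$ uses only the formulas, and makes sense for every structure. Since Skolemised formulas have quantifier-free matrices, $\Pi$ is a blueprint. If a group acts on both $\fA$ and $M(\fA)$, and $\pi$ is equivariant, then the whole construction is equivariant.
\end{Con}

\section{A machine which reproduces itself}\label{S:reproduce}

Let $X_0=V_\omega$ and $X_{\xi+1}=H(\beth_\xi^+)$, and take unions at limits. Thus $|X_\xi|=\beth_\xi$. For the moment, let $r\subseteq\omega$ code an arbitrary blueprint $\Phi_r$ for the language of the structures defined below, and write $C(\fA)=C(\Phi_r(\fA))$.

For each limit ordinal $\zeta<\theta$, the set $I_\zeta=\{\xi<\zeta\mid\zeta<\beth_\xi^+\}$ is a nonempty final segment of $\zeta$, because $\zeta<\beth_\zeta$. We will define a group $K(\zeta,\xi)$ for each $\xi\in I_\zeta$. This is the piece which stage $\xi+1$ leaves for use at stage $\zeta$. The following definitions are made by simultaneous recursion on $\xi$.

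\begin{enumerate}
\item[(a)] For any $\zeta\geq\xi$, let $P(\zeta,\xi)$ be the iterated semidirect product, over $\eta<\xi$, of the groups $\bigoplus_{\zeta'>\zeta}K(\zeta',\eta)$. Earlier terms act on later ones, as specified in (d), and inverse limits are taken at limit ordinals. The elements of $P(\zeta,\eta+1)$ belong to $X_{\eta+1}$.

\item[(b)] Let $\fX(\zeta,\xi)$ be the structure consisting of $(X_\xi,\in,r)$, where $r$ is a unary predicate, together with disjoint copies of the sets $P(\zeta,\eta+1)$ for $\eta<\xi$. It has a predicate for $X_\xi$, a relation for the projections between these copies, and a relation for the maps $(u,v)\mapsto u^{-1}v\in X_\xi$ on each copy. The group $P(\zeta,\xi)$ acts on this structure, by left translation on the copies and trivially on $X_\xi$.

\item[(c)] For limit $\zeta$, let $B_\zeta$ be the machine which Construction \ref{Con:B} produces from the chain $C(\fX(\zeta,\xi))$, $\xi\in I_\zeta$. Take the standard realisation of $B_\zeta$ with one level for each index. Let $K(\zeta,\xi)\leqslant E\rtimes\Gamma$ be generated by $E_\xi^+$, $E_\xi^-$, the copies of $k$ for the arrows into $E_\xi^-$, and the tori and the copy of $\Q$ of level $\xi$. This group depends only on the chain up to $\xi$.

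\item[(d)] The group $K(\zeta,\xi)$ is normalised by every $K(\zeta,\eta)$ with $\eta<\xi$, and each of its elements is centralised by all but finitely many of them. So their iterated semidirect product acts on it. The group $P(\zeta,\xi)$ acts on all these groups by functoriality. Together these give an action of the semidirect product of the two. The pieces $K(\zeta',\eta)$ with $\zeta'<\zeta$ are declared to act trivially.
\end{enumerate}

Write $\fX_\xi=\fX(\xi,\xi)$ and $P_\xi=P(\xi,\xi)$. For limit $\zeta$, the structure $\fX_\zeta$ is the union of the $\fX(\zeta,\xi)$, and so $B_\zeta$ exposes a realisation of $C(\fX_\zeta)$.

Our machines will be born in the order
\[
M_0,\ \Pi_0,\ \Pi_0',\ M_1,\ \Pi_1,\ \Pi_1',\ \dots,\ B_\omega,\ M_\omega,\ \Pi_\omega,\ \Pi_\omega',\ \dots
\]
Their birth times are as follows. $M_0$ is born at time $0$, and $\Pi_\xi$ is born $12$ steps after $M_\xi$. For limit $\zeta$, the earlier birth times have supremum $\omega\zeta$, and $B_\zeta$ is born at time $\omega\zeta+\omega+3$. Every other machine is born $\omega+3$ steps after its predecessor. Let $s_0=3$, and let $s_{n+1}$ be $3$ steps after the birth of $M_{\lambda_n+1}$. A line of length $\rho$, in a machine born at time $b$, is said to \emph{expire} at time $b+1+\rho$.

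The switches require some \emph{special pieces}. For a group $\Lambda$ and a $\Lambda$-module $E$, consider the group
\[
(E\otimes J_1)\rtimes(\Lambda\times\Theta).
\]
It has the normal subgroup $E=E\otimes\F$, and its projection onto $\Lambda$ has $2$-perfect kernel. For the $n^{th}$ switch, take one such group for each of the pairs $(J_3^*,\Theta_n)$, $(J_1^*,\Theta_n')$ and $(O_n,L_n\rtimes\langle\sigma_n\rangle)$, omitting the first if $n=0$. We assign \emph{release times} to a chain of normal subgroups in each of them, in accordance with Definition \ref{D:schedule}.
\begin{itemize}
\item In the first, $E$ is released at $s_n$, and the whole group at $s_n+1$.
\item In the second, $E$ is released at $s_n+2$, and the whole group at $s_n+3$.
\item In the third, $E$ is released at $s_n+2$, the preimage of $L_n$ at $s_n+4$, and the whole group at $s_{n+1}$.
\end{itemize}
For each release, take a delay line which expires one step earlier, on the quotient by the previously released subgroup.

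\begin{Def}
For limit $\zeta$, let $M_\zeta=C(\fX_\zeta)$. Let $M_0$ be $C(\fX_0)$, with the special pieces of the $0^{th}$ switch adjoined as direct factors, together with their lines.

The discrete machine $M_{\xi+1}$ is obtained from $C(\fX_{\xi+1})$ by forming the semidirect product of its group with $\bigoplus_\zeta K(\zeta,\xi)\leqslant P_{\xi+1}$. For each $\zeta$, we add delay lines on $K(\zeta,\xi)$ and on $K(\zeta,\xi)/(E_\xi^+\oplus E_\xi^-)$, which expire at times $\omega\zeta+\omega$ and $\omega\zeta+\omega+2$. If $\xi=\lambda_n$, we also adjoin the special pieces of the $(n+1)^{st}$ switch.
\end{Def}

The group $P_\xi$ acts on $M_{\xi+1}$ by automorphisms, trivially on the special pieces. For a structure $\fA$, let $\fA^+$ be obtained by adjoining all the subsets of $\fA$ as new elements, together with the membership relation and a predicate for the old elements.

\begin{Lem}\label{L:fixed}
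We can choose $r$ so that there are blueprints $\Pi=\Phi_r$ and $\Pi'$, given by Construction \ref{Con:P}, with the following property. For every $\xi<\theta$, the machine $\Pi_\xi=\Pi(\fX_\xi)$ exposes a realisation of $\Pi_\xi'=\Pi'(\fX_\xi^+)$, and $\Pi_\xi'$ exposes a realisation of $M_{\xi+1}$. Both do so $P_\xi$-equivariantly.
\end{Lem}

\begin{proof}
We first check that the family $\fX_\xi^+\mapsto M_{\xi+1}$ is definable, where both $\xi$ and $r$ are allowed to vary.

The structure $(X_{\xi+1},\in,r)$ is uniformly interpretable in $\fX_\xi^+$, by means of well-founded extensional relations on subsets of $X_\xi$. It is a transitive model of $ZFC$ without the power set axiom. It correctly defines $\xi$ and the sequence $(X_\eta\mid\eta\leq\xi)$, which is one of its elements. Given this sequence and $r$, the recursion (a)--(d) is absolute. The groups $K(\zeta,\eta)$ with $\eta<\xi$ form a set of hereditary cardinality at most $\beth_\xi$. Each $K(\zeta,\xi)$, each special piece of $M_{\xi+1}$, and the length of each line of $M_{\xi+1}$ also belongs to $X_{\xi+1}$. The rest of $|M_{\xi+1}|$ is built from these by forming finite tuples and quotients and by applying $\Phi_r$. Hence $|M_{\xi+1}|$, the group $P_\xi$ and its action are uniformly interpretable in $(X_{\xi+1},\in,r)$.

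The threads through the copies of the sets $P(\xi,\eta+1)$ form a definable subset of $\fX_\xi^+$. It is a copy of $P_\xi$, on which the map $(u,v)\mapsto u^{-1}v\in X_{\xi+1}$ is definable. Let a thread $u$, followed by a code for $x\in|M_{\xi+1}|$, be a name for $u\cdot x$. Relations between names can be expressed using only the elements $u^{-1}v$, so they are definable. This naming is $P_\xi$-equivariant. Let $\Pi'$ be the resulting blueprint. It does not depend on $r$.

Next, the family $\fA\mapsto\Pi'(\fA^+)$ is definable. Each element of $|\Pi'(\fA^+)|$ comes from a finite substructure of $\fA^+$. So it can be named by an enumeration $(\bar a,\bar u)$ of that substructure, together with an integer. A relation between finitely many such names depends only on the integers and on the quantifier-free type of the tuples in $\fA^+$, and this type is first-order expressible in $\fA$ with the sets as predicates. This naming is equivariant under $\Aut\fA$. Let $\Pi$ be the resulting blueprint. Again it does not depend on $r$.

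Now let $r$ be a code for $\Pi$.
\end{proof}

\section{The normaliser tower}\label{S:tower}

In this section, we will construct a schedule, and so complete the proof of Theorem \ref{T:main}. Fix $r$ as in Lemma \ref{L:fixed}. List the machines in order as $M^j$, $j<\theta$, with birth times $b_j$.

The groups $P_\xi$ act on the machines as described in Section \ref{S:reproduce}. So we can define
\[
\cW_{\leq j}=W(M^j)\rtimes\cW_{<j},\qquad \cW_{<j}=\varprojlim_{i<j}\cW_{\leq i},
\]
where $\cW_{<j}$ acts through its coordinates in the groups $K(\zeta,\xi)$. We regard each of these groups as a subgroup of the later ones.

The \emph{ordinary pieces} are the groups $K(\zeta,\xi)$, the groups of the machines $C(\fX_\xi)$, and the groups of threads of $B_\zeta$, $\Pi_\xi$ and $\Pi_\xi'$. We order the pieces by birth, putting the group of $C(\fX_{\xi+1})$ after the $K(\zeta,\xi)$, and we write products with later pieces on the left.

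For each $j>0$, we have a realisation $E_j$ of $M^j$ and groups $Y_j^1\leqslant Y_j^2=Y_j^1\rtimes\Gamma$. These lie in a group $\widehat Y_j$, which we call the $j^{th}$ \emph{component}. If $M^j=B_\zeta$, then $\widehat Y_j$ is the iterated semidirect product of all the $K(\zeta,\xi)$, the subgroup $Y_j^2=E_j\rtimes\Gamma$ consists of the elements of finite support, and $Y_j^1=E_j$. Otherwise $\widehat Y_j$ is a single ordinary piece of the preceding machine. We say that $Y_j^1$ is \emph{released} at time $b_j-2$, and $Y_j^2$ at time $b_j$. In every case, the corresponding delay lines expire one step earlier. Each special piece is also counted as a component.

We will repeatedly use the following consequence of the construction.
\begin{enumerate}
\item[$(*)$] A piece acts on a different component only if the piece is some $K(\zeta,\xi)$ and that component is ordinary and is released before time $\omega\zeta$. It then preserves the distinguished subgroups of that component and the functions $f$ of its lines, and it maps each delay line to itself.
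\end{enumerate}

We begin by factoring out the scalars $k^*$ and the modules $\Q[\ol W_i/I_i]$ of all the machines. The quotient of $\cW_{<j}$ has the form $(\bA\rtimes\bU)\rtimes\bY$. Here $\bA$ is the product, over all indices of the machines concerned, of the direct sums of the spaces $A$; the group $\bU$ is defined similarly; and $\bY$ is formed from the pieces.

Let $\ol H_0=1$, and take unions at limits. Let $\ol H_{t+1}$ be the normaliser of $\ol H_t$ in the quotient group formed from the machines born before $t$; if a machine is born at time $t$, also adjoin its subgroup $\prod_iI_i$.

By induction, together with Lemma \ref{L:due} below, we have $\ol H_t=\bA_t\bU_t\bY_t$. The group $\bU_t$ is the whole of $\bU$ at successor stages, and consists of the elements of bounded support at limit stages. Indeed, $\bU$ normalises $\ol H_t$. If $auy$ normalises $\ol H_t$, then $y$ normalises $\bA_t$ and $\bY_t$, and so $y$ and $a$ separately normalise $\ol H_t$. On the lines born before $t$,
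\begin{equation}\label{E:recursion}
\bA_{t+1}=\{a\mid[a,\bU_t\bY_t]\subseteq\bA_t\}.
\end{equation}
Thus $\bA_t$ is a rational vector space. It splits as a direct product over any partition of the lines into two $\bY_t$-invariant sets, and each factor obeys the same recursion. By \eqref{E:line}, if $\bY_t$ acts trivially on a line born at time $b$, and $t=b+1+\beta$, then the factor on that line is $A(f+\beta)$.

\begin{Lem}\label{L:stall}
Let $\mathcal J$ be a set of lines born before time $t_0$, on which $\bY_{t_0}$ acts trivially. For a line in $\mathcal J$ with factor $A(g)$ at time $t_0$, define the \emph{excess} of $a\in A$ to be the least $n<\omega$ with $a\in A(g+n)$, or $\infty$ if there is none. Let $t>t_0$.
\begin{enumerate}
\item[(a)] $\bA_t$ contains every element of $\bA$ which is supported in $\mathcal J$ and has all its coordinates in the initial spaces $A(f)$.
\item[(b)] Every element of $\bA_t$ has bounded finite excess outside a finite subset of $\mathcal J$.
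\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) follows by induction on $t_0$ from \eqref{E:recursion}, since at a limit stage the elements of $\bU_{t_0}$ have bounded support. Part (b) is clear for $t=t_0+1$ and is preserved at limits. Suppose that it holds at $t$ and fails for $a\in\bA_{t+1}$. Choose distinct lines $\ell_n\in\mathcal J$ on which $a$ has excess greater than $n+1$. On $\ell_n$, choose an elementary matrix $u_n$ such that $[a,u_n]$ has excess greater than $n$. Then $u=(u_n)\in\bU_t$, and $[a,u]\in\bA_t$ violates (b).
\end{proof}

We will use two consequences of Lemma \ref{L:stall}.

First suppose that $\mathcal J$ consists of delay lines which expire no earlier than $t_0+\omega$. If $y$ moves the base point of such a line, then $yA(f)$ contains vectors of arbitrarily large excess. Hence an element of $\bY$ which normalises $\bA_t$ moves only finitely many base points in $\mathcal J$.

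Next suppose that $\mathcal J$ consists of the weight lines of a machine born at time $b$, and let $t_0=b+1$. For $t\geq b+\omega$, the factor of $\bA_t$ on $\mathcal J$ consists exactly of the elements of bounded excess. A thread preserves this factor if and only if it changes the functions $f$ by a bounded amount.

Combining these observations with $(*)$ and the descriptions of $Y^2$ in Section \ref{S:machines}, we obtain the following.
\begin{enumerate}
\item[$(**)$] If $t\geq b_j-3$ and $y\in\bY$ preserves the factor of $\bA_t$ on the lines of the $j^{th}$ component, then the $j^{th}$ component of $y$ lies in $Y_j^2$.
\end{enumerate}

Say that $y\in\bY$ is \emph{due} at time $t$ if each of its components lies in the subgroup released by time $t$ and, for every limit ordinal $\mu$, only finitely many of its coordinates in the groups $K(\zeta,\xi)$ with $\xi<\mu\leq\zeta$ are nontrivial. Each machine contains only the direct sum of its groups $K(\zeta,\xi)$. So, at any given time, only finitely many pieces in the support of a due element have been born but not completely released.

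\begin{Lem}\label{L:due}
$\bY_{t+1}$ is the set of elements which are due at time $t+1$.
\end{Lem}

\begin{proof}
We argue by induction on $t$. The inductive hypothesis shows that $\bY_t$ acts trivially on the delay lines which have not expired at time $t$, and on all machines born after $t$. It also justifies the above applications of Lemma \ref{L:stall}.

Let $y\in\bY_{t+1}$. Then $y$ fixes the base point of every unexpired delay line. If a machine with weight lines was born at $b$ and $b<t<b+\omega$, then it follows that $y$ acts on these lines by translations which preserve $f$; and such translations are trivial. Together with $(**)$, this shows that every component of $y$ has been released. The finiteness condition follows from Lemma \ref{L:stall}, applied at $t_0=\omega\mu$ to the lines of the groups $K(\zeta,\xi)$ with $\xi<\mu\leq\zeta$. (If $t\leq\omega\mu$, these coordinates are all trivial.) So $y$ is due.

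Conversely, suppose first that $y$ lies in a subgroup released at time $t+1$. By $(*)$ and the inductive hypothesis, $y$ normalises $\bY_s$ for all $s\leq t$. It preserves the functions $f$ on all lines, except for finitely many expired delay lines and possibly its own weight lines. By \eqref{E:recursion}, it preserves the factor of $\bA_t$ on the nonexceptional lines. On the exceptional delay lines the factor is the whole space, and the weight lines were dealt with above. Hence $y\in\bY_{t+1}$.

Every due element is the product of such an element with one whose components were released earlier. So it remains to treat an element $y$ of the latter kind when $t$ is a limit ordinal. Given $s<t$, write $y=y''y'$, where $y'$ is the part of $y$ in the machines born by time $s$. By the finiteness condition, $y'$ is due at some time before $t$, and so $y'\in\bY_t$. Also $y''$ centralises $\ol H_s$. It follows that $y$ normalises $\ol H_t$.
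\end{proof}

\begin{Lem}\label{L:perfect}
The elements of $\bY_t$ which are supported on completely released ordinary components form a $2$-perfect group.
\end{Lem}

\begin{proof}
We can suppose that $t$ is a successor ordinal. The released part of each ordinary piece has the form $N\rtimes D$. Here $D$ is a product of $\Q$ and finitely many tori $k^*$, and is centralised by all earlier pieces. The group $N$ has a finite series, invariant under the piece and all earlier pieces, whose factors are $k$-spaces; and on each factor, one of the tori of $D$ acts faithfully by scalars. In Construction \ref{Con:P}, we count the diagonal subgroup of $B$ among the tori.

Let $\mathcal J$ be the set of pieces in the support of a given element. The due elements supported in $\mathcal J$ form a group $N_{\mathcal J}\rtimes D_{\mathcal J}$, where $D_{\mathcal J}$ is divisible and abelian. Each piece is acted on by only finitely many pieces in $\mathcal J$. So we can recursively choose $c\in D_{\mathcal J}$ whose torus coordinates in each piece have odd prime orders, distinct from each other and from those used in the pieces acting on it, and whose coordinates in $\Q$ are trivial.

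On each factor of each series, $c$ has finite order, and some power of $c$ is a nontrivial scalar. Hence $c-1$ is bijective on each factor. Lifting through the factors in order, and taking threads at limits, we see that $x\mapsto x^{-1}x^c$ maps $N_{\mathcal J}$ onto itself. Thus $N_{\mathcal J}\rtimes D_{\mathcal J}$ is $2$-perfect.
\end{proof}

We can now define the schedule. For $j>0$, there is a natural homomorphism $\cW_{<j}\to\widehat Y_j\rtimes P$, where $P$ is the group $P_\xi$ which acts on $M^j$. Call an element \emph{tame at $j$} if its image lies in $Y_j^2\rtimes P$. A tame element $w\in\cW_{<j}$ has an image $\gamma_j(w)\in\Gamma_0\rtimes P$ and an image $\delta_j(w)\in\Delta\leqslant W(M^j)$. Let $w$ act on $E_j$ as $\gamma_j(w)$. Together with the action of $W(M^j)$, this gives an action on $E_j$ of the elements of $\cW_{\leq j}$ which are tame at $j$. Let $W_0=W(M_0)$. By induction, an element of $\cW_{\leq j}$ which is tame at every index up to $j$ is determined by its image in $W_0$ and its actions on the $E_i$, $i\leq j$.

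For a successor ordinal $t$, let $H_t$ be the full preimage of $\ol H_t$ in $\cW_{<j}$, where $M^j$ is the first machine not born before $t$. If $t=b_j$, embed this group in $\cW_{\leq j}$ by $h\mapsto\delta_j(h)h$; it then acts on $E_j$ through the whole of $\Gamma$. Take unions at limits. By Lemma \ref{L:due}, we obtain an ascending chain
\[
H_t\leqslant W_0\times\prod_{0<b_j\leq t}GL(E_j).
\]

Let $\cW(t)$ be the group formed from the machines born by time $t$. Then $H_{t+1}$ projects isomorphically onto $N_{\cW(t)}(H_t)$. At a successor stage which is not a birth time, this is immediate. At a birth time, it holds because the centraliser of $\Delta$ in $W(M^j)$ is the preimage of $\prod_iI_i$. At a limit stage, $H_t$ consists of the elements of bounded support in the preimage of $\ol H_t$. Their conjugates also have bounded support, since they centralise all sufficiently late machines.

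\begin{Lem}\label{L:S1}
The chain $(H_t)$ satisfies \textup{(S1)}.
\end{Lem}

\begin{proof}
Let $\varphi\in\mathbb W_t$ normalise $H_t$. It suffices to show that $\varphi$ comes from $\cW(t)$. We prove by induction on $j$ that $\varphi$ preserves each $E_i$, $i\leq j$, and agrees there and in $W_0$ with a tame element of $\cW_{\leq j}$. This is clear for $j=0$.

Let $0<b_j\leq t$. The earlier steps give an element $w\in\cW_{<j}$ which normalises the projection of $H_t$. By $(**)$, $w$ is tame at $j$. For $i\geq j$, let $N_i$ be the image under $\gamma_j$ of the kernel of the action of $H_t$ on $E_i$. If $i>j$, then $\Gamma_0\leqslant N_i$, since $H_{b_j}$ acts trivially on $E_i$. On the other hand, each element of $\Gamma_0\cap N_j$ acts on $E_j$ as an element of $W(M^j)$, and so commutes with the arrows. Hence $\Gamma_0\nleqslant N_j$. Since $\gamma_j(w)$ normalises $\Gamma_0$, it follows that $\varphi$ preserves $E_j$.

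Write the action of $\varphi$ on $E_j$ as $g\gamma_j(w)$. Let $H$ be the projection of $H_t$ to $\cW_{\leq j}$. Then $g$, extended by the identity on the earlier coordinates, conjugates $wHw^{-1}$ onto $H$. Two tame elements of $\cW_{\leq j}$ which agree on the earlier coordinates differ by an element of $W(M^j)$.

Each $\gamma\in\Gamma_0$ is induced on $E_j$ by an element of $wHw^{-1}$, and so $g\gamma g^{-1}\in W(M^j)\gamma$. Each element of $\Delta$ is induced by an element of $H$, and so $g^{-1}\Delta g\leqslant W(M^j)$. By Lemma \ref{L:confine}, $g\in W(M^j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Theorem \ref{T:reduction}, it is enough to check the remaining requirements of Definition \ref{D:schedule}. The conditions on the times are clear, and $W_0$ is countable. Each machine with subscript $\xi$ has cardinality at least $\beth_\xi$, which gives the condition on $\dim E_j$. Each $\cW_{\leq j}$ is built from hypoabelian groups by extensions, products and inverse limits, and so is hypoabelian.

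For (S2), map $H_t$ onto its released subgroups in the special pieces, and in the ordinary component, if any, of which only $Y_j^1$ has been released. Compose with the maps $Y_j^1\to E_j$ and $(E\otimes J_1)\rtimes(\Lambda\times\Theta)\to\Lambda$, leaving unchanged any special piece of which only $E$ has been released. By Lemma \ref{L:due}, this is an epimorphism onto $E(t)\times\Lambda(t)$, and $H_{t+1}$ acts as required. The kernel has a finite series whose factors are divisible groups, the group in Lemma \ref{L:perfect}, and the $2$-perfect kernels of the maps just mentioned. So it is $2$-perfect.

For (S3), let $K$ be the kernel of $H_{b_j}\to\Gamma$. Then $K$ is generated by $H_{b_j-1}$ and the divisible group $\bA_{b_j}$. So $K/K^2$ is a quotient of the $\Gamma$-module $E_j\oplus L_n/L_n^2$, in which the second summand is trivial. There is an exact sequence
\[
H_0(\Gamma,K/K^2\otimes E_j)\to H_1(H_{b_j},E_j)\to H_1(\Gamma,E_j),
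\]
and now (S3) follows from Lemma \ref{L:homology}.
\end{proof}

\end{document}
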